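\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{problem}{Problem}
\newcommand{\R}{\mathbb{R}}

\title[Minimal surfaces of genus three and index one]{Minimal surfaces of genus three and index one in positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a metric of positive sectional curvature on the octahedral space $S^3/O^*$ that contains a closed embedded two-sided minimal surface of genus $3$, index $1$ and nullity $0$. We obtain immersed surfaces with the same properties in infinitely many $3$-manifolds, among them $S^3$, $RP^3$ and the Poincar\'e sphere. We also show that the surface used in the earlier construction on $RP^3$ has index at least $4$.
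\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed $3$-manifold with positive Ricci curvature. By Hamilton \cite{hamilton} it is diffeomorphic to a spherical space form, so its Heegaard genus is at most $2$. Ketover, Marques and Neves \cite{kmn} realize this genus by a minimal surface of index one. For an arbitrary closed two-sided minimal surface of index one, the known bound is $genus\leq 3$, Ros \cite{ros1}, and Schoen conjectured that genus $3$ does not occur, see \cite{neves}. Viana \cite{viana} proved the conjecture for embedded surfaces when $M$ has constant curvature and large fundamental group. It also holds in sufficiently pinched convex hypersurfaces of $\R^4$, Ambrozio, Carlotto and Sharp \cite{acs}. For higher index, Caniato \cite{caniato} has recently shown that $genus\leq 8\cdot index$.

The closest work to ours is that of Ros \cite{ros2}. Its main theorem states that the conjecture fails for a metric of positive sectional curvature on $RP^3$. Ros asks which other manifolds carry an example, and whether they are finite in number. The proof in \cite{ros2} rests on the assertion that a certain twisted version of the Schwarz $P$ surface has index one. We show in Proposition \ref{half} that this surface has index at least $4$, so we cannot rely on that result. To our knowledge, the following theorem gives the first example outside $RP^3$, and the first complete proof that Schoen's conjecture fails.

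\begin{theorem}\label{main}
Let $O^*$ be the binary octahedral group, of order $48$, acting on the quaternions $\R^4$ by left multiplication. There is an $O^*$-invariant closed hypersurface $E\subset\R^4$ with positive principal curvatures such that $E/O^*$ contains a closed embedded two-sided minimal surface of genus $3$, index $1$ and nullity $0$. In particular, such a surface exists for a metric of positive sectional curvature on $S^3/O^*$.
\end{theorem}

If self-intersections are allowed, the finiteness question has a negative answer, and the ambient space can be simply connected.

\begin{theorem}\label{immersed}
Let $M$ be a spherical space form with a Seifert fibration over the orbifold $S^2(2,p,q)$, where $1\leq p\leq 3$ and $p\leq q\leq 4$, or $(p,q)=(3,5)$. Then $M$ has a metric of positive sectional curvature with a closed immersed two-sided minimal surface of genus $3$, index $1$ and nullity $0$.
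\end{theorem}

Here a cone point of order $1$ is a regular point. The circle action $(tz,t^2w)$ on $S^3$ gives fibrations of $S^3$ and of the lens spaces $L(n,2)$, $n$ odd, over $S^2(2,1,1)$, and of $RP^3$ over $S^2(2,1,4)$. The theorem also covers every space form of tetrahedral, octahedral or icosahedral type, see \cite{scott}.

\vspace{.2cm}

The plan of the proof of Theorem \ref{main} is due to Ros \cite{ros2}: reglue the $P$ surface inside a singular flat space, smooth the space as a convex hypersurface, and apply the implicit function theorem. He glues opposite faces of a cube by a half turn. We use one eighth of a turn, and this raises two difficulties. The first is that the symmetries no longer determine the index. We bound the index form from below by an explicit quadratic form in finitely many variables. The second is that the $P$ surface does not close up under this gluing. We replace it by a different minimal surface with the same Gauss image.

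For Theorem \ref{immersed} we twist along a single curve, and wind the resulting surface many times around the short fibres of a Seifert fibration.

\begin{remark}
We do not determine all the manifolds that carry an embedded example. In particular, we do not claim that the statement of \cite{ros2} about $RP^3$ is false, only that the surface used there does not prove it.
\end{remark}

\section{Preliminaries}

Let $\Sigma$ be a closed minimal surface with unit normal $N$ in a $3$-manifold. Its index form is
\[
Q(f)=\int_\Sigma |\nabla f|^2-\big(Ric(N)+|A|^2\big)f^2,\qquad f\in H^1(\Sigma).
\]
The {\it index} is the largest dimension of a subspace where $Q$ is negative definite, and the {\it nullity} is the dimension of the kernel of $Q$. If $Q(1)<0$ and $Q$ is positive definite on a hyperplane, then the index is $1$ and the nullity is $0$. By the implicit function theorem, a minimal surface of nullity $0$ persists under smooth small changes of the metric near it, with the same index and nullity.

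If the ambient space is flat and $\Sigma$ is not totally geodesic, the local Gauss maps induce on $\Sigma$ a conformal metric of curvature $1$ with cone points. We call it the {\it spherical metric}. In this metric
\[
Q(f)=\int |\nabla f|^2-2f^2 .
\]
In this section and in Section \ref{secP}, integrals and mean values of functions refer to the spherical metric. We write $Q_\Omega$ for the integral over a domain $\Omega$.

\vspace{.2cm}

We will use two classical theorems, see \cite{dhs}. By Rad\'o's theorem, a minimal disc whose boundary projects one-to-one onto a convex plane curve is a graph. By Krust's theorem, the conjugate of a minimal graph over a convex domain is a graph.

The next construction goes back to Smyth \cite{smyth}. Let $\Pi\subset S^2$ be a convex geodesic quadrilateral with consecutive sides $\gamma_1,\dots,\gamma_4$. The outer unit conormal along $\gamma_i$ is a constant vector $n_i\in\R^3$. Denote by $\omega_{ij}$ the angle between $n_i$ and $n_j$.

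\begin{lemma}\label{quad}
There is a minimal immersion $X:\Pi\to\R^3$, continuous at the vertices, whose Gauss map is the identity and which has the following properties.
\begin{itemize}
\item[$i)$] $X(\gamma_i)$ lies in a plane $\langle X,n_i\rangle=F_i$, which the surface meets orthogonally. Along $\gamma_i$ we have $X'=rN'$, where $r$ does not vanish and has opposite signs on adjacent sides. The angle of the surface at $\gamma_i\cap\gamma_j$ is $\omega_{ij}$.
\item[$ii)$] Let $\ell_i=\int_{\gamma_i}r$. The conjugate surface is bounded by a polygon with edge vectors $\ell_in_i$. If $\mathcal A$ is the area of $X$, then
\[
\sum \ell_in_i=0,\qquad 2\mathcal A=-\sum\ell_iF_i .
\]
\item[$iii)$] The function $h=\langle X,N\rangle$ satisfies $\Delta h+2h=0$, has outer normal derivative $F_i$ on $\gamma_i$, and
\begin{equation}\label{edge}
\int_{\gamma_i}h=\ell_i+\sum_{j=i\pm1}\frac{F_i\cos\omega_{ij}-F_j}{\sin\omega_{ij}} .
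\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Let $\zeta$ map $\Pi$ conformally onto a rectangle with sides parallel to the axes, vertices going to vertices. Then ${\rm Re}(d\zeta^2)$ is a traceless Codazzi tensor. Viewed as an $\R^3$-valued $1$-form it is closed, and we let $X$ be a primitive. At a vertex of angle $\theta$ we have $|dX|\sim dist^{\,\pi/\theta-2}$. Hence $X$ is continuous there and has angle $\pi-\theta$.

The sides are principal lines of the tensor, so $dX(N')=rN'$ and $dX(n_i)=-rn_i$ on $\gamma_i$. This gives $i)$ and the description of the conjugate boundary. The area formula is the divergence theorem for the position vector.

Finally $X=\nabla h+hN$, so $dX=\nabla^2h+h\,Id$ and $h''+h=r$ on $\gamma_i$. At the vertex $\gamma_i\cap\gamma_j$, the outward derivative of $h$ along $\gamma_i$ is $(F_j-F_i\cos\omega_{ij})/\sin\omega_{ij}$. Integrating, we obtain (\ref{edge}).
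\end{proof}

We are free to translate $X$ and to multiply it by a nonzero real number. Formula (\ref{edge}) also holds for a linear function $h=\langle a,N\rangle$, with $F_i=\langle a,n_i\rangle$ and $\ell_i=0$.

\section{The flat octahedral space}\label{secO}

The group $O^*$ is formed by the $48$ unit quaternions that cover the rotations of a cube. Its elements with positive real part are $1$, the six quaternions $(1\pm i)/\sqrt2$, $(1\pm j)/\sqrt2$, $(1\pm k)/\sqrt2$, and the eight quaternions $(1\pm i\pm j\pm k)/2$. Consider the convex function
\[
\mu(w)=\max_{\gamma\in O^*}\langle w,\gamma\rangle,\qquad w\in\R^4 .
\]
The level set $\{\mu=1\}$ is the boundary of a convex polytope, and $O^*$ permutes its facets simply transitively. Write the points of the facet ${\rm Re}\,w=1$ as $1+(\sqrt2-1)(xi+yj+zk)$. In these coordinates the facet is the truncated cube
\[
C=\{\,|x|,|y|,|z|\leq 1,\quad |x|+|y|+|z|\leq 1+\sqrt2\,\}.
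\]
Left multiplication by $(1+k)/\sqrt2$ takes the octagonal face $z=-1$ to the face $z=1$ and rotates the $(x,y)$-plane by $\pi/4$. So in the quotient these faces are identified by the screw motion $\sigma_z$ about the $z$-axis with angle $\pi/4$ and translation length $2$. The other octagons are identified by the analogous motions $\sigma_x$ and $\sigma_y$. This is the classical description of $S^3/O^*$, see \cite{montesinos}.

We denote by $M_0$ the open flat manifold formed by the interior of $C$ and its open octagonal faces, with these identifications.

\begin{lemma}\label{smooth}
Let $U$ be a relatively compact open subset of $M_0$. There is a smooth closed $O^*$-invariant convex hypersurface $E_0\subset\R^4$ such that $E_0/O^*$ contains an isometric copy of $U$. Moreover, $E_0$ is a $C^\infty$ limit of $O^*$-invariant hypersurfaces with positive principal curvatures.
\end{lemma}

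\begin{proof}
Let $\mu_\varepsilon$ be the convolution of $\mu$ with a radial mollifier of radius $\varepsilon$. It is smooth, convex and invariant under all the symmetries of the polytope. For small $\varepsilon$, the set $\{\mu_\varepsilon=1\}$ is a smooth hypersurface. It agrees with $\{\mu=1\}$ outside an $O(\varepsilon)$-neighbourhood of the $2$-dimensional faces.

Near a compact subset of an open octagon, $\mu$ is the maximum of two linear functions. There the hypersurface is the product of a piece of the octagon and a plane curve with a rounded corner, so it is flat. The rounding changes the length of this curve by $O(\varepsilon)$, and by the same amount for all octagons. Hence it only changes the common translation length of $\sigma_x,\sigma_y,\sigma_z$ from $2$ to $2+O(\varepsilon)$. For small $\varepsilon$, a dilation of $\{\mu_\varepsilon=1\}$ is therefore the required $E_0$.

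The level sets $\{\mu_\varepsilon+t|w|^2=1\}$, $t\downarrow0$, give the approximation.
\end{proof}

\section{Twists of the Schwarz $P$ minimal surface}\label{secP}

We recall the geometry of the $P$ surface, see \cite{karcher,ross}. Its piece $S$ in the cube $[-1,1]^3$ is a sphere with six holes, invariant under the $48$ symmetries of the cube. It meets each face orthogonally along a convex curve around the centre of the face. We choose $N$ pointing away from the coordinate axes.

The piece $H=S\cap[0,1]^3$ is a hexagon. Its consecutive sides are $x_0,y_1,z_0,x_1,y_0,z_1$, where $x_t$ lies in the plane $x=t$, and likewise for $y$ and $z$. The function $N_x$ vanishes on $x_0\cup x_1$, with outer normal derivative $-1$. It is positive elsewhere in $H$ and has zero normal derivative on the other four sides. The same holds for $N_y$ and $N_z$ with the corresponding sides.

The mirrors of the cube cut $S$ into $48$ congruent quadrilaterals. The Gauss map takes $S\cap\{0\leq x\leq y\leq z\}$ bijectively onto
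\[
K=\{N\in S^2:\ 0\leq N_x\leq N_y,\ \ 0\leq N_z\leq N_y\}.
\]
We number the sides of $K$ so that $\gamma_1,\gamma_2,\gamma_3,\gamma_4$ correspond to the planes $z=1$, $x=0$, $y=z$, $x=y$. Their conormals are
\[
n_1=-e_z,\qquad n_2=-e_x,\qquad n_3=\frac{e_z-e_y}{\sqrt2},\qquad n_4=\frac{e_x-e_y}{\sqrt2}.
\]
Thus $\omega_{34}=\pi/3$, and the other three angles are right. The sides $\gamma_1,\gamma_2$ have length $\pi/4$, and $\gamma_3,\gamma_4$ have length $\alpha=\arcsin(1/\sqrt3)$.

In the spherical metric, the boundary curves of $S$ are geodesics of length $2\pi$. Given an angle $\theta$, identify the point of $S\cap\{z=-1\}$ with normal $N$ with the point of $S\cap\{z=1\}$ whose normal is $N$ rotated by $\theta$ about $e_z$. Do the same in the other two directions. We obtain a closed orientable surface $\Sigma_\theta$ of genus $3$ with a spherical metric. The rotations of the cube act on it by isometries. The surface $\Sigma_0$ is the $P$ surface in the cubic torus, and $\Sigma_\pi$ is the twisted surface of \cite{ros2}.

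\begin{theorem}[Ross \cite{ross}, see also \cite{es}]\label{ross}
$\Sigma_0$ has index $1$, and the kernel of its index form is spanned by $N_x,N_y,N_z$.
\end{theorem}

\begin{lemma}\label{hex}
Let $f\in H^1(H)$.
\begin{itemize}
\item[$i)$] If $f\neq0$ has mean value zero, then $Q_H(f)>0$. The same is true on $K$.
\item[$ii)$] If $\int_{z_0\cup z_1}f=0$, then $Q_H(f)\geq0$, with equality only for multiples of $N_z$.
\end{itemize}
\end{lemma}

\begin{proof}
In $i)$, extend $f$ to $\Sigma_0$ by even reflections. The first eigenfunction in the spherical metric is constant, and no nonzero linear function of $N$ is even in $x$, $y$ and $z$. So Theorem \ref{ross} applies.

In $ii)$ we have $Q_H(N_z,f)=0=Q_H(N_z)$. Thus $Q_H(f)=Q_H(f-cN_z)$ for every $c$, and we choose $c$ to make the mean value zero.
\end{proof}

\subsection{The half turn}

The next result is not used in the proofs of our theorems, but it shows which variations have to be controlled. The argument is a polarization, see \cite{bs}.

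\begin{proposition}\label{half}
The index of $\Sigma_\pi$ is at least $4$.
\end{proposition}

\begin{proof}
The hexagon $H$ contains the segment $\{x+y=1,\ z=1/2\}$, which divides it into two halves. Let $H^+$ be the half bounded by $x_0,z_1,y_0$, and $H^-$ the other. The half turn about the segment interchanges $H^+$ with $H^-$ and $N_x$ with $N_y$. Define
\[
v=\min(N_x,N_y)\ \text{ on }H^+,\qquad v=\max(N_x,N_y)\ \text{ on }H^- .
\]
Then $v$ is continuous, it vanishes on $x_0\cup y_0$, and
\[
Q_H(v)=Q_{H^+}(N_x)+Q_{H^+}(N_y)=Q_H(N_x)=0 .
\]
If $Q_H$ were nonnegative on the functions vanishing on $x_0\cup y_0$, then $v$ would be a minimizer, hence analytic. This is impossible, because $v=N_x$ on one open set and $v=N_y$ on another. So some $f$ vanishing on $x_0\cup y_0$ has $Q_H(f)<0$.

Extend $f$ to $S$ so that it is odd in $x$ and $y$ and even in $z$. It is then invariant under $-Id$. Since the gluing of $\Sigma_\pi$ identifies antipodal points of $\partial S$, the function $f$ descends to $\Sigma_\pi$. Permuting the coordinates gives three such functions. These and the constant function have different parities, so they are $Q$-orthogonal, and all four have $Q<0$.
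\end{proof}

\begin{remark}
We refer here to the arXiv version of \cite{ros2}. Claim 2 in the proof of its Theorem 4 splits an eigenspace under the half turns about the straight lines of the $P$ surface. These motions interchange the two sides of the surface, whereas the rotation axes of the gluing group $I222$ all lie on one side. So they do not normalize that group, and they need not preserve the eigenspace.
\end{remark}

\subsection{An inequality on the quadrilateral}

We now bound $Q_K(f)$ in terms of the integrals of $f$ over the sides. The idea comes from the lower bounds for eigenvalues given by Crouzeix--Raviart finite elements, see \cite{cg}. We use exact Jacobi functions in place of polynomials. Put
\begin{align*}
B(a,b,c,d)={}&22(a^2+b^2)+31(c^2+d^2)-28ab-34cd\\
&+10(ac+bd)-38(ad+bc).
\end{align*}

\begin{lemma}\label{kite}
Let $f\in H^1(K)$ and $I_i=\int_{\gamma_i}f$. Then
\[
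6\,Q_K(f)\geq B(I_1,I_2,I_3,I_4).
\]
If all the $I_i$ vanish and $f\neq0$, then $Q_K(f)>0$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{quad} to $K$. As $\sum\ell_in_i=0$, we can normalize $X$ so that $\ell=(1,-1,\sqrt2,-\sqrt2)$. The conjugate polygon is then congruent to the boundary of the graph of $(s,t)\mapsto st$ over the unit square. By Rad\'o's theorem the conjugate surface is a minimal graph, so it minimizes area among graphs with that boundary. Therefore
\[
\mathcal A\leq\int_0^1\!\!\int_0^1\sqrt{1+s^2+t^2}\,ds\,dt=\frac{\sqrt3}{3}+\frac23\log(2+\sqrt3)-\frac{\pi}{18}<1.2808,
\]
and $L=1/\mathcal A>0.7807$.

Let $J$ be the space spanned by $N_x,N_y,N_z$ and $h$. Its elements satisfy $\Delta j+2j=0$ and have constant normal derivatives $F=(F_1,\dots,F_4)$ on the sides. The linear functions give all the vectors $F$ orthogonal to $\ell$, while $h$ has $\langle\ell,F\rangle=-2\mathcal A$. So $F$ is a system of coordinates on $J$. For a general $j\in J$, formula (\ref{edge}) holds with $\ell_i$ replaced by $-\frac L2\langle\ell,F\rangle\ell_i$, and $Q_K(j)=\sum F_i\int_{\gamma_i}j$.

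The map taking $F$ to the vector of side integrals preserves the orthogonal planes $\{(s,s,t,t)\}$ and $\{(s,-s,t,-t)\}$. On them it has the matrices
\[
C_+=\begin{pmatrix}-1&-1\\-1&-1/\sqrt3\end{pmatrix},\qquad
C_-=\begin{pmatrix}1-L&1-\sqrt2L\\1-\sqrt2L&\sqrt3-2L\end{pmatrix}.
\]
As $\det C_+<0$, the first plane contains a function $j_0$ with $Q_K(j_0)<0$. By Lemma \ref{hex} $i)$ there is no plane on which $Q_K\leq0$. Hence $Q_K$ is positive definite on the $Q_K$-orthogonal complement of $j_0$. This proves that $C_->0$. It also proves the last assertion, since a function with zero side integrals is $Q_K$-orthogonal to $J$.

Given $f$, let $j\in J$ have the same side integrals, and put
\[
s_\pm=I_1\pm I_2,\qquad t_\pm=I_3\pm I_4 .
\]
Viewing the matrices as quadratic forms, we get
\[
2Q_K(f)\geq 2Q_K(j)=C_+^{-1}(s_+,t_+)+C_-^{-1}(s_-,t_-).
\]
For the first term,
\[
C_+^{-1}(s,t)=-s^2+\tfrac{3+\sqrt3}{2}(s-t)^2\geq -s^2+\tfrac73(s-t)^2 .
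\]
For the second, consider
\[
\begin{pmatrix}6&4\\4&8\end{pmatrix}^{-1}-C_-=
\begin{pmatrix}L-\frac34&\sqrt2L-\frac98\\[2pt] \sqrt2L-\frac98&2L+\frac3{16}-\sqrt3\end{pmatrix}.
\]
This form is nondecreasing in $L$. At $L=0.7807$ its diagonal entries are $0.0307$ and $0.01684\ldots$, and its off-diagonal entry is $-0.02092\ldots$, so it is positive definite. Thus $C_-^{-1}(s,t)\geq6s^2+8st+8t^2$. We conclude that
\[
6Q_K(f)\geq-3s_+^2+7(s_+-t_+)^2+18s_-^2+24s_-t_-+24t_-^2,
\]
and the right side equals $B(I_1,I_2,I_3,I_4)$.
\end{proof}

The form $B(a,0,c,d)$ is positive definite, as its leading minors are $22$, $657$ and $6048$. Let a star denote minimization over the corresponding variable. Completing squares gives
\begin{equation}\label{stars}
\begin{gathered}
B(a,*,*,d)=\tfrac1{107}\big(1032a^2-4704ad+2016d^2\big),\\
B(*,0,c,*)=\tfrac{2016}{107}c^2,\qquad B(*,*,c,0)=\tfrac{43}4c^2 .
\end{gathered}
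\end{equation}
In each case $B$ is positive definite in the starred variables.

\subsection{One eighth of a turn}

\begin{theorem}\label{index}
The form $Q$ on $\Sigma_{\pi/4}$ has index $1$ and nullity $0$.
\end{theorem}

\begin{proof}
We show that $Q(f)>0$ for every $f\neq0$ with mean value zero. We regard $f$ as a function on $S$ that satisfies the gluing conditions. The half turns about the coordinate axes commute and act on $\Sigma_{\pi/4}$, so we may assume that each of them takes $f$ to $\pm f$.

The reflections of the cube do not act on $\Sigma_{\pi/4}$, but they act on $S$. Hence $Q(f)$ is the sum of the values of $Q_S$ on the components of $f$ with given parities in $x,y,z$.

Suppose first that $f$ is invariant under the three half turns. Then $f=f_1+f_2$, where $f_1$ is even and $f_2$ is odd in each coordinate. Lemma \ref{hex} $i)$ applies to $f_1$. The function $f_2$ vanishes on the side $\gamma_2$ of each of the $48$ quadrilaterals, so Lemma \ref{kite} gives $Q_S(f_2)>0$ unless $f_2=0$. Thus $Q(f)>0$.

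Otherwise we may assume that $f$ is invariant only under the half turn about the $z$-axis. Then $f=u+g$, where
\begin{itemize}
\item[$\circ$] $u$ is even in $x$ and $y$ and odd in $z$,
\item[$\circ$] $g$ is odd in $x$ and $y$ and even in $z$.
\end{itemize}
The quarter turn about the $z$-axis is an involution on this class of functions. So the following two claims complete the proof.

\vspace{.2cm}

Claim 1. {\it If the quarter turn preserves $f$, then $Q(f)>0$.}

\vspace{.2cm}

Here $g$ is odd with respect to the plane $x=y$, so it has mean value zero on $H$. The integrals of $f$ over the boundary curves at $z=1$ and $z=-1$ agree, because these curves are glued. As $g$ is even and $u$ is odd in $z$, we get $\int_{z_1}u=0$. Also $u=0$ on $z_0$. Lemma \ref{hex} gives $Q(f)\geq0$, with equality only if $f$ is a multiple of $N_z$. But $N_z$ does not satisfy the gluing condition at $x=\pm1$.

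\vspace{.2cm}

Claim 2. {\it If the quarter turn takes $f$ to $-f$, then $Q(f)>0$.}

\vspace{.2cm}

Now $u$ is odd and $g$ is even with respect to the plane $x=y$. So $Q(f)=16\,(Q_\Omega(g)+Q_\Omega(u))$, where $\Omega=H\cap\{y\leq x\}$. This domain consists of three copies of $K$, whose sides lie in the following planes:
\[
\begin{array}{c|cccc}
 &\gamma_1&\gamma_2&\gamma_3&\gamma_4\\ \hline
y\leq z\leq x&x=1&y=0&x=z&y=z\\
z\leq y\leq x&x=1&z=0&x=y&y=z\\
y\leq x\leq z&z=1&y=0&x=z&x=y
\end{array}
\]
Let $g_1,g_2$ be the integrals of $g$ over the sides $\gamma_1$ of the first two quadrilaterals, and define $u_1,u_2$ in the same way.

Parametrize the boundary curves at $x=\pm1$ by $N=(0,\sin\psi,\cos\psi)$. The two sides just mentioned are $0\leq\psi\leq\pi/4$ and $\pi/4\leq\psi\leq\pi/2$. In terms of the values at $x=1$, the gluing condition reads
\[
(u-g)(\psi+\pi/4)=(u+g)(\psi).
\]
About $\psi=\pi/2$ the function $u$ is odd and $g$ is even. Integrating over the two intervals, we obtain $u_2-g_2=u_1+g_1$ and $-u_2-g_2=u_2+g_2$. That is,
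\begin{equation}\label{glue}
u_1=-g_1-2g_2,\qquad u_2=-g_2 .
\end{equation}

Let $s$ and $t$ be the integrals of $g$ over the interior sides in $y=z$ and $x=z$. As $g$ vanishes on $y=0$, Lemma \ref{kite} gives
\[
6Q_\Omega(g)\geq B(g_1,0,t,s)+B(g_2,*,*,s)+B(*,0,t,*).
\]
By (\ref{stars}), the right side multiplied by $107$ is
\begin{multline*}
2354g_1^2+1032g_2^2+5333(s^2+t^2)-3638st\\
+1070g_1t-4066g_1s-4704g_2s .
\end{multline*}
Completing squares in $s+t$ and $s-t$, we find that its minimum over $s,t$ is
\[
2354g_1^2+1032g_2^2-\frac{(1498g_1+2352g_2)^2}{7028}-\frac{(2568g_1+2352g_2)^2}{14304}.
\]
Hence $6Q_\Omega(g)\geq q_1(g_1,g_2)$ for a quadratic form $q_1$ which, with coefficients rounded to three decimals, is
\[
q_1\approx14.707\,g_1^2-17.263\,g_1g_2-1.326\,g_2^2 .
\]

Now let $s$ and $t$ denote the corresponding integrals of $u$, and let $m$ be its integral over the side $\gamma_2$ of the first quadrilateral. As $u$ vanishes on $z=0$ and on $x=y$,
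\begin{align*}
6Q_\Omega(u)&\geq B(u_1,m,t,s)+B(u_2,0,0,s)+B(*,*,t,0)\\
&=22(u_1^2+u_2^2)+2\langle V,Y\rangle+\langle WY,Y\rangle ,
\end{align*}
where $Y=(m,t,s)$, $V=(-14u_1,\,5u_1,\,-19u_1-19u_2)$ and
\[
W=\begin{pmatrix}22&-19&5\\-19&\frac{167}4&-17\\5&-17&62\end{pmatrix}.
\]
This matrix is positive definite, with
\[
W^{-1}=\frac1{121573}\begin{pmatrix}9198&4372&457\\4372&5356&1116\\457&1116&2230\end{pmatrix}.
\]
So $6Q_\Omega(u)\geq q_2(u_1,u_2)=22(u_1^2+u_2^2)-\langle W^{-1}V,V\rangle$, and
\[
q_2\approx4.227\,u_1^2-13.499\,u_1u_2+15.378\,u_2^2 .
\]

Substituting (\ref{glue}), we obtain $q_1+q_2=c_1g_1^2-c_2\,g_1g_2+c_3g_2^2$ with
\[
c_1>18.9,\qquad 0<c_2<13.9,\qquad c_3>3.9 .
\]
Since $c_2^2<194$ and $4c_1c_3>294$, this form is positive definite. Thus $Q(f)\geq0$. If equality holds, then $g_1=g_2=0$. All the other side integrals of $g$ and $u$ then vanish, because each minimum above is attained at a single point. The last assertion of Lemma \ref{kite} gives $f=0$, which proves the claim.
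\end{proof}

\section{The main results}

So far $\Sigma_{\pi/4}$ is an abstract surface. We now realize it in the flat manifold $M_0$ of Section \ref{secO}.

\begin{proposition}\label{realize}
$M_0$ contains a closed embedded two-sided minimal surface which, with its spherical metric, is isometric to $\Sigma_{\pi/4}$.
\end{proposition}

\begin{proof}
{\it The fundamental piece.} The midpoint of the side $\gamma_1$ of $K$ is $\beta=(\sin\frac\pi8,\cos\frac\pi8,0)$. Let $R_0$ be the half turn about $\beta$. Then $\Pi=K\cup R_0K$ is a convex quadrilateral. It has two short sides $\gamma_3$ and $R_0\gamma_3$ of length $\alpha$, and two long sides of length $\alpha+\pi/4<\pi/2$, contained in $N_x=0$ and $N_x=N_y$.

Let $X:\Pi\to\R^3$ be given by Lemma \ref{quad}, and put $D=X(\Pi)$. Since $R_0$ preserves $d\zeta^2$, we have $X\circ R_0=R\circ X$, where $R$ is the half turn about the normal line at $X(\beta)$. Translate $X$ so that the long sides lie in the planes $x=0$ and $x=y$. As $R$ interchanges these planes, its axis meets the $z$-axis, and we place the intersection at $o=(0,0,1)$.

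The plane of $X(\gamma_3)$ does not contain $o$. Otherwise all four planes would, and the area formula would give $\mathcal A=0$. So we can scale about $o$, by a factor of either sign, to make it the plane $y=z$. The four planes now bound the tetrahedron
\[
T=\{0\leq x\leq y\leq z\leq 2-(x+y)/\sqrt2\}.
\]
Its vertices are $0$, $(0,0,2)$, $v=(2\sqrt2-2)(1,1,1)$ and $R(v)$.

Let $\ell$ and $-\ell'$ be the signed lengths of the short and the long sides of $D$. Taking $o$ as origin in Lemma \ref{quad} $ii)$, we get
\[
\mathcal A=\ell/\sqrt2,\qquad \ell'=\ell\,(1+\sqrt2)/\sqrt2 .
\]
In particular $\ell,\ell'>0$. The conjugate polygon projects along $\beta$ onto a parallelogram of area $\ell\ell'\cos(\pi/8)/\sqrt2$. By the theorems of Rad\'o and Krust, the interior of $D$ is a graph. Also $\mathcal A$ is at least the area of the parallelogram, so $\ell'\leq1/\cos(\pi/8)$. Therefore
\begin{equation}\label{radius}
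\frac{\ell}{\sin\alpha}=\frac{\ell'}{\sin(\alpha+\pi/4)}\leq\frac{\sqrt6}{(1+\sqrt2)\cos(\pi/8)}<1.1 .
\end{equation}

\vspace{.2cm}

{\it The position of $D$.} Take a side of $\Pi$, with arc length parameter $\varphi\in[0,e]$. Let $a$ be the vertex of $T$ common to its plane and to the planes of the two adjacent sides. The function $k=\langle X-a,N\rangle$ satisfies $k''+k=r$ and $k'(0)=k'(e)=0$. Hence
\[
k(\varphi)=\frac1{\sin e}\int_0^e\cos\big(\min(\varphi,\psi)\big)\cos\big(e-\max(\varphi,\psi)\big)\,r(\psi)\,d\psi .
\]
So $k$ has the sign of $r$, and $|k|<1.1$ by (\ref{radius}).

Now $X-a=kN+k'N'$. Since $kr>0$, this vector turns monotonically from $\pm N(0)$ to $\pm N(e)$, through the angle $e$, where $\pm$ is the sign of $r$. Its length is greatest at a point where $k'=0$, so it is less than $1.1$.

For $\gamma_3$ we have $a=0$ and $r>0$. So $X(\gamma_3)$ lies in the sector of radius $1.1$ with vertex $0$, between the rays through $v$ and $R(v)$. On this sector
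\[
\langle \,\cdot\,,\beta\rangle\leq1.1\sqrt{1-\langle n_3,\beta\rangle^2}<0.84,
\]
while $\langle \,\cdot\,,\beta\rangle>1.08$ on the edge joining $v$ to $R(v)$. For the long side in $x=y$ we have $a=v$ and $r<0$. Its image lies in the sector of radius $1.1$ with vertex $v$, between the rays through $0$ and $(0,0,2)$, and $v$ is at distance greater than $1.17$ from the $z$-axis. The other two sides are the images of these under $R$.

Thus the sides of $D$ are simple arcs which, apart from their ends, lie in the four open faces of $T$. By the maximum principle, the interior of $D$ lies in the interior of $T$. Hence $D$ is embedded.

On a long side, $\langle N,\beta\rangle$ is positive and concave, and $r<0$. So $\langle X,\beta\rangle$ has no interior maximum there. It follows that $\langle X,\beta\rangle<0.84$ on $\partial D$, and then on $D$. As $0\leq x\leq y$, we deduce that
\begin{equation}\label{prism}
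y<0.91\quad\text{ and }\quad x+y<0.91\sqrt2\qquad\text{ on }D .
\end{equation}
In particular, $z<0.91$ on $X(\gamma_3)$ and $z>1.09$ on $X(R_0\gamma_3)$.

\vspace{.2cm}

{\it The closed surface.} Let $S'$ be the union of the images of $D$ under the $48$ symmetries of the cube. These images lie in distinct chambers, and the angles of $D$ equal the corresponding dihedral angles. By the reflection principle, $S'$ is a smooth embedded minimal surface, and its boundary lies outside $[-1,1]^3$. By (\ref{prism}), its part in $[-1,1]^3$ lies in $C$ and meets $\partial C$ only in the open octagons.

Near the plane $z=1$, the surface $S'$ consists of the eight images of $D$ under the group generated by the reflections in $x=0$ and $x=y$. The half turn $R$ preserves $D$ and normalizes this group, so it preserves the union of these eight pieces. Now $\sigma_z$ is the half turn about the line $\R(1,1,0)$, which is a symmetry of $S'$, followed by $R$. Hence $\sigma_z$ takes the eight pieces that cross $z=-1$ to the eight that cross $z=1$, respecting the normals. The same holds for $\sigma_x$ and $\sigma_y$. So $S'\cap C$ closes up to an embedded two-sided minimal surface $\Sigma\subset M_0$.

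The screw motions identify the $48$ copies of $D$ in pairs, and in each pair they interchange the halves $X(K)$ and $X(R_0K)$. Therefore $\Sigma$ is tiled by the $48$ images of $X(K)$. Joined along the mirrors, these form a copy of $S$ with its spherical metric. Its boundary curves are glued by the screw motions, which rotate $N$ by $\pi/4$. This is the definition of $\Sigma_{\pi/4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{index}, the surface $\Sigma$ of Proposition \ref{realize} has genus $3$, index $1$ and nullity $0$. Lemma \ref{smooth} places a neighbourhood of $\Sigma$ isometrically in $E_0/O^*$. Let $E$ be an invariant hypersurface with positive principal curvatures, close enough to $E_0$. The implicit function theorem gives the required surface in $E/O^*$. This manifold has positive sectional curvature by the Gauss equation, and radial projection identifies it with $S^3/O^*$.
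\end{proof}

\begin{proof}[Proof of Theorem \ref{immersed}]
{\it The flat model.} If $q\leq4$, we start with the $P$ surface and put $k=2$. If $q=5$, we start with a Schwarz $H$ surface whose genus $3$ quotient has index $1$ and nullity $3$, and put $k=3$. Such $H$ surfaces exist by Ejiri and Shoda \cite{es}.

In both cases the period lattice is the sum of a horizontal lattice $\Lambda$ and a vertical one, see \cite{karcher}. A horizontal reflection divides the genus $3$ surface into two halves, along two convex curves. We take the $z$-axis through the centre of one of these curves. The rotation $\rho$ of order $k$ about it is a symmetry of the surface. Let $G$ be the plane group generated by $\Lambda$ and the rotation of order $2k$ about the origin. Then $\R^2/G$ is the flat orbifold $S^2(2,4,4)$ or $S^2(2,3,6)$. The vertical lines over the points of order $2k$ are axes of necks, and they miss the periodic surface.

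Cut the genus $3$ surface along the curve around the $z$-axis, and reglue it by $\rho$. We obtain a surface $\Sigma'$ of genus $3$ on which $\rho$ acts, with the same first and second fundamental forms. We claim that $\Sigma'$ has index $1$ and that the kernel of $Q$ is spanned by $N_z$.

The $\rho$-invariant functions are the same as on the original surface, so the claim holds among them. A function $f$ orthogonal to all of them has mean value zero on each half, in the spherical metric. By even reflection, $Q(f)\geq0$ on each half, with equality only if $f=\langle N,a_\pm\rangle$ there, for horizontal vectors $a_\pm$. Continuity along the uncut curve gives $a_+=a_-$, and along the other curve it gives $\rho a_+=a_+$. Then $f=0$, which proves the claim.

Let $U=\Sigma'\times(-t_0,t_0)$ be a thin flat normal neighbourhood of $\Sigma'$. Its holonomy consists of elements of $G$ composed with vertical translations. So the developing map defines an orbifold map $\Phi:U\to\R^2/G$ and a closed $1$-form $dz$ on $U$. The metric of $U$ is $\Phi^*h_0+dz^2$, where $h_0$ is the flat orbifold metric. The image of $\Phi$ omits a neighbourhood of the cone points of order $2k$.

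\vspace{.2cm}

{\it The metric on $M$.} The base $\mathcal O=S^2(2,p,q)$ is obtained from $\R^2/G$ by lowering the order of one or two of the omitted cone points. The metric $h_0$ is the double of a Euclidean triangle. Increase slightly its angles at the altered vertices, and double the resulting spherical triangle, scaled to have the same area.

Near an altered vertex of new order $m$, this metric is $dr^2+\phi(r)^2d\theta^2$, with $\phi$ strictly concave and $\phi'(0)<1/m$. Replace $\phi$ near $0$ by a strictly concave function that starts at a small $r_0>0$ as $\frac1m\sin(r-r_0)$. In this way we get a smooth orbifold metric $h_1$ on $\mathcal O$ with curvature $\kappa>0$, as close as we wish to $h_0$ in $C^\infty$ on the image of $\Phi$.

The Seifert fibration $\pi:M\to\mathcal O$ is given by an action of $\R/\mathbb Z$, with generator $\xi$. Choose an invariant $1$-form $\eta$ with $\eta(\xi)=1$ and $d\eta=c\,\pi^*dA_{h_1}$, where $c$ is constant. We have $c\neq0$, for otherwise $\eta$ would be closed and not exact. The curvature operator of
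\[
g_\delta=\pi^*h_1+\delta^2\eta^2
\]
has eigenvalues $\kappa-3\tau^2$, $\tau^2$, $\tau^2$, where $\tau=c\delta/2$. So $g_\delta$ has positive sectional curvature for small $\delta>0$.

\vspace{.2cm}

{\it The immersion.} The pullback of $M$ by $\Phi$ is a principal circle bundle over $U$. Its curvature form is exact, because $\Phi$ is not onto. As $H^2(U,\mathbb Z)$ has no torsion, the bundle is trivial, and $\Phi$ lifts to a map $s:U\to M$.

Rounding the periods of $dz/\delta$ to integers, we find maps $u_\delta:U\to\R/\mathbb Z$ with $\delta\,du_\delta\to dz$ smoothly as $\delta\to0$. Let $s_\delta=u_\delta\cdot s$. Then
\[
s_\delta^*g_\delta=\Phi^*h_1+(\delta\,s^*\eta+\delta\,du_\delta)^2\longrightarrow\Phi^*h_1+dz^2 .
\]
Choosing first $h_1$ and then $\delta$, we make $s_\delta^*g_\delta$ a Riemannian metric as close as we wish to the flat one. Then $s_\delta$ is a local isometry, and $\xi/\delta$ lifts to a Killing field $Z$ close to $\partial_z$.

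By the implicit function theorem, there is a small graph over $\Sigma'$ whose mean curvature in this metric is $\lambda N_z$, for some $\lambda\in\R$. Let $\nu$ be its unit normal. The first variation of area along $Z$ vanishes, so $\lambda\int N_z\langle Z,\nu\rangle=0$. As $\langle Z,\nu\rangle$ is close to $N_z$, we get $\lambda=0$. Thus $s_\delta$ takes the graph to an immersed minimal surface in $M$. By continuity, the first eigenvalue of its index form is negative and the third is positive. The second is zero, since $\langle Z,\nu\rangle$ is a Jacobi function.

It remains to remove this null direction. Two minimal sheets either coincide locally or meet in a nowhere dense set. So there is a ball in $M$ where the image of the surface is a single embedded disc. Let $d$ be the signed distance to the disc, and let $\chi\geq0$ be a cutoff function supported in the ball and positive somewhere on the disc. Consider the metric $e^{2t\chi d^2}g_\delta$. The surface is still minimal, with the same fundamental forms, while $Ric(\nu)$ decreases by $4t\chi$. A nonzero Jacobi function cannot vanish on an open set. Hence, for small $t>0$, the second eigenvalue becomes positive, the first stays negative, and the sectional curvature stays positive.
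\end{proof}

The surfaces of Theorem \ref{immersed} wind many times around the fibres, and we see no way to make them embedded. So the finiteness question of \cite{ros2} remains open for embedded surfaces, as do the cases of $S^3$ and, in view of Proposition \ref{half}, of $RP^3$.

The metric of Theorem \ref{main} is nearly flat along the surface, and our estimates do not reach constant curvature. By Viana's theorem, only finitely many round space forms can contain an embedded example. The octahedral space is a natural candidate.

\begin{problem}
{\it Does $S^3/O^*$, with its metric of constant curvature, contain an embedded minimal surface of genus $3$ and index one?}
\end{problem}

\end{document}
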